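\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\sHom}{{\mathcal H}om}
\newcommand{\End}{{\rm End}}
\newcommand{\add}{{\rm add}\,}
\newcommand{\perf}{{\rm perf}\,}
\newcommand{\tr}{{\rm tr}}
\newcommand{\sh}[1]{\langle #1\rangle}

\begin{document}
\title{The categorical McKay correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
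\maketitle

\begin{abstract}
Kuznetsov conjectured that a Gorenstein variety has at most one strongly crepant categorical resolution. Such a resolution is given without a $t$-structure or a tilting object, and Hu and Schimpf have recently found a counterexample of dimension four.

We prove uniqueness for surfaces with Kleinian singularities of all types and for Gorenstein terminal threefolds. Locally, and in every dimension, we show that each strongly crepant categorical resolution of a compound Du Val singularity has a tilting object and is a non-commutative crepant resolution in the sense of Van den Bergh. For Kleinian singularities we can also drop regularity, and find that every crepant partial categorical resolution is geometric.
\end{abstract}

\section{Introduction}

McKay's correspondence \cite{mck} attaches an affine Dynkin diagram $\Gamma$ to each finite subgroup $G\subset SL_{2}(\C)$. Its derived form, due to Kapranov-Vasserot \cite{kv}, identifies three categories: equivariant sheaves on the plane, modules over the preprojective algebra $\Pi_{\Gamma}$, and sheaves on the minimal resolution $X$ of $\C^{2}/G$. When $-1\in G$, Brav \cite{brav}, starting from Kirillov's work on $\mathbb{P}^{1}$ \cite{kir}, related these to a fourth category by means of height functions. With $\widetilde{G}=G/\pm 1$ one has
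$$D^{b}_{\widetilde{G}}(T^{*}\mathbb{P}^{1})\simeq D^{b}(\Pi_{\Gamma})\simeq D^{b}_{G}(\C^{2})\simeq D^{b}(X).$$

Each of the four is a smooth Calabi-Yau category, proper over $\C^{2}/G$. According to a philosophy of Bondal-Orlov \cite{bo}, this alone should explain why they agree. Kuznetsov \cite{kuz} called such categories {\it strongly crepant categorical resolutions} and conjectured that any two of them, for a given Gorenstein variety, are equivalent \cite[Conjecture 4.10]{kuz}.

In dimension at most three this is known for two kinds of resolution. Bridgeland \cite{flops} treated resolutions by varieties. Van den Bergh \cite{vdb1,vdb2}, Iyama-Reiten \cite{ir}, and Iyama-Wemyss \cite{iw} treated resolutions by algebras. All of these arguments take place in an abelian category, which a categorical resolution does not provide. In dimension four, Hu-Schimpf \cite{hs} have disproved the conjecture.

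\medskip

Our aim is to prove it for Kleinian singularities and for their deformations, the compound Du Val singularities. Let $R$ be the complete local ring of a compound Du Val singularity of any type and any dimension. Theorem~\ref{cdv} shows that every strongly crepant categorical resolution $\D$ of $R$ has a tilting object, giving an equivalence
$$\D\simeq D^{b}(\End_{R}(M))$$
with a non-commutative crepant resolution. For a Kleinian singularity this algebra is Morita equivalent to the completion of $\Pi_{\Gamma}$. Thus the hearts, the $\Gamma$-configurations of spherical objects, and the braid group action studied in \cite{brav} are all forced by regularity and Serre duality. For a terminal threefold singularity, $\D$ exists only if there is an ordinary crepant resolution, and is then its derived category.

Theorem~\ref{global} is the global statement: a surface with Kleinian singularities, or a Gorenstein terminal threefold, has at most one strongly crepant categorical resolution. The fourfold of \cite{hs} has compound Du Val singularities along a curve, and its exotic resolution is glued from standard ones. Our local theorem says that over any compound Du Val point nothing worse than a non-commutative crepant resolution can occur.

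The heart of the paper is Theorem~\ref{surface}, which concerns surfaces and makes no use of regularity. We build the tautological bundles of the McKay correspondence one at a time. On $X$ they are obtained from reflexive modules by pulling back and dividing by torsion \cite{av}, an operation that has no meaning in $\D$. Instead we look for an object mapping onto a reflexive module in a way that survives every `cover'. Such an object exists because there are only finitely many indecomposable reflexive modules. Local duality then gives it a universal property, which forces its self-extensions to vanish. The following table may serve as a guide.

\begin{center}
\begin{tabular}{c|c}
Geometry & Crepant categories\\
\hline\hline
Structure sheaf & An object $\OO$ with $R\Hom(\OO,\OO)=R$\\ \hline
Trivial canonical bundle & Trivial Serre functor over $R$\\ \hline
Tautological bundles & Tautological objects\\ \hline
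Pull-back modulo torsion & Minimal essential pairs\\ \hline
Smoothness & Finite modules are perfect\\ \hline
\end{tabular}
\end{center}

\begin{rem}
Kuznetsov's conjecture also asserts that a strongly crepant resolution embeds in every other categorical resolution. We do not address this part. Nor do we treat threefold singularities that are not compound Du Val, since their hyperplane sections carry infinitely many indecomposable reflexive modules.
\end{rem}

Section~\ref{affine} recalls the algebraic McKay correspondence, gives the definitions, and proves the duality lemma that we need. Section~\ref{sectsurface} treats Kleinian singularities, Section~\ref{sectcdv} passes to higher dimension, and Section~\ref{sectglobal} to varieties.

\section{The affine McKay correspondence and local duality}\label{affine}

Modules are right modules. We write $\add T$ for the summands of finite sums of copies of $T$, and $\sh{T}$ for the thick subcategory generated by $T$.

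Let $R=\C[[x,y]]^{G}$ with $G\subset SL_{2}(\C)$ finite. A finitely generated $R$-module is reflexive if and only if it is maximal Cohen-Macaulay, that is, if and only if $R\Hom_{R}(-,R)$ sends it to a module in degree zero. We collect some standard facts, for which see \cite{aus,buch,ir,kiwy}.

\begin{theorem}\label{facts}
Let $M$ be a reflexive $R$-module with $R\in\add M$, and set $\Lambda=\End_{R}(M)$.
\begin{enumerate}
\item There are finitely many indecomposable reflexive $R$-modules $M_{i}$, indexed by the vertices of $\Gamma$. Those other than $R$ correspond to the exceptional curves of the minimal resolution.
\item The functor $\Hom_{R}(M,-)$ is an equivalence from reflexive $R$-modules to $\Lambda$-modules that are reflexive over $R$. The latter form a Frobenius category whose stable category is $D_{sg}(\Lambda)=D^{b}(\Lambda)/\perf\Lambda$.
\item The algebra $\Lambda$ is derived equivalent to the partial resolution $X_{M}$ that extracts the curves with $M_{i}\in\add M$. It has finite global dimension if and only if every $M_{i}$ lies in $\add M$, and is then Morita equivalent to the completion of $\Pi_{\Gamma}$.
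\end{enumerate}
\end{theorem}

\subsection{Crepant categories}

For the moment let $R$ be any complete local normal Gorenstein $\C$-algebra with residue field $\C$. Call a complex {\it finite} if its total cohomology is finitely generated over $R$.

\begin{defn}\label{crepant}
A {\it crepant category} over $R$ is a category $\D=\perf A$, where $A$ is a finite dg $R$-algebra, together with
\begin{enumerate}
\item an isomorphism $A\simeq R\Hom_{R}(A,R)$ in the derived category of bimodules over $R$,
\item an object $\OO\in\D$ for which $R\rightarrow R\Hom(\OO,\OO)$ is an isomorphism.
\end{enumerate}
It is {\it regular} if every finite dg $A$-module is perfect. A {\it strongly crepant categorical resolution} of $R$ is a regular crepant category that is not a product of two non-zero triangulated categories.
\end{defn}

The first condition says that the Serre functor over $R$ is the identity. It provides traces $\tr:R\Hom(F,F)\rightarrow R$ such that the trace of a composition gives an isomorphism
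\begin{equation}\label{duality}
R\Hom(F,E)\simeq R\Hom_{R}(R\Hom(E,F),R).
\end{equation}
The second says that $\perf R$ embeds in $\D$. Indecomposability is needed for uniqueness, since otherwise one could take the product with the derived category of a projective Calabi-Yau variety placed over the closed point. The algebra $A$ may have cohomology in both positive and negative degrees.

\begin{example}\label{geometric}
Let $W$ be a regular scheme, proper over $R$, and let $\D\subset D^{b}(W)$ be admissible. Then $\D=\perf A$ with $A$ finite. A finite $A$-module defines an $R$-linear functor on $\perf W$ with finite values, and such a functor is represented by a bounded coherent complex \cite{bnp}. So every finite $A$-module is perfect. Thus Definition~\ref{crepant} includes the strongly crepant resolutions constructed in \cite{kuz} and considered in \cite{hs}, with the Serre functor understood at the dg level. There $W$ is birational to ${\rm Spec}\,R$, which we do not require.

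It also includes $D^{b}(\End_{R}(M))$ whenever $M$ is reflexive, $R\in\add M$, and $\End_{R}(M)$ is maximal Cohen-Macaulay of finite global dimension. These are non-commutative crepant resolutions in the sense of \cite{vdb2}.
\end{example}

\begin{lemma}\label{split}
Let $T$ be an object of a crepant category $\D$ with $\Hom(T,T[j])=0$ for $j\neq0$. If $R\Hom(T,E)$ is perfect over $\End(T)$ for every $E\in\D$, then $\D=\sh{T}\times T^{\perp}$.
\end{lemma}

\begin{proof}
The evaluation map $R\Hom(T,E)\otimes^{L}_{\End(T)}T\rightarrow E$ has source in $\sh{T}$ and cone in $T^{\perp}$. By (\ref{duality}) there are no morphisms between these subcategories in either direction.
\end{proof}

\subsection{Tautological objects}

From here to the end of Section~\ref{sectsurface}, $R$ is Kleinian and $\D$ is a crepant category over $R$. For $E\in\D$ put $M_{E}=\Hom(\OO,E)$, and for $f:F\rightarrow E$ let $M_{f}:M_{F}\rightarrow M_{E}$ be the induced map.

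\begin{defn}
An object $T\in\D$ is {\it tautological} if $\OO$ is a summand of $T$, if $\Hom(T,T[j])=0$ for $j\neq0$, and if $\End(T)\rightarrow\End_{R}(M_{T})$ is an isomorphism.
\end{defn}

For instance $\OO$ is tautological. Fix a tautological object $T$, and write $M=M_{T}$ and $\Lambda=\End(T)$. Following the silting reduction of Iyama-Yang \cite{iy}, consider
$$\E=\{E\in\D\;|\;\Hom(T,E[j])=0=\Hom(E,T[j])\mbox{ for }j\neq0\}.$$
This subcategory contains $T$ and is closed under extensions and summands. By (\ref{duality}), $E\in\E$ if and only if one of $R\Hom(T,E)$ and $R\Hom(E,T)$ is a reflexive module in degree zero, and then both are. In particular $M_{E}$ is reflexive, and a triangle with terms in $\E$ gives a short exact sequence of reflexive modules.

Let $U={\rm Spec}\,R\setminus\{\m\}$. We may restrict $A$-modules to $U$, where reflexive modules become vector bundles. For $E\in\E$, let $E^{\circ}$ be the cone of the evaluation map $M_{E}\otimes\OO\rightarrow E$ over $U$. The sheaf of morphisms from $\OO$ to $E^{\circ}$ vanishes in all degrees, and by (\ref{duality}) so does the sheaf of morphisms in the other direction. We obtain an orthogonal decomposition
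\begin{equation}\label{punctured}
E|_{U}=(M_{E}\otimes\OO)|_{U}\oplus E^{\circ}.
\end{equation}
On the first summand $\tr$ is the usual trace for vector bundles, multiplied by the unit $\tr(1_{\OO})$. We rescale so that this unit is $1$. Note that $T^{\circ}=0$, since $\End(T)=\End_{R}(M)$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item For $E\in\E$ and $T'\in\add T$ we have $\Hom(T',E)=\Hom_{R}(M_{T'},M_{E})$ and $\Hom(E,T')=\Hom_{R}(M_{E},M_{T'})$.
\item For $E\in\E$ there is a triangle $E\rightarrow T'\rightarrow E\sh{1}$ with $T'\in\add T$ and $E\sh{1}\in\E$. For $F\in\E$ and $j\geq1$ we have
$$\Hom(F,E\sh{1}[j])\simeq\Hom(F,E[j+1]).$$
\item Write $E\sh{n}$ for the result of iterating 2. For arbitrarily large $n$, the modules $M_{E\sh{n}}$ and $M_{E}$ are isomorphic up to summands in $\add M$.
\item If $R\Hom(T,E)$ fails to be perfect over $\Lambda$ for some $E\in\D$, then it fails to be perfect for some $E\in\E$.
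\end{enumerate}
\end{lemma}

\begin{proof}
1. All of these modules are reflexive, and the natural maps are isomorphisms over $U$ by (\ref{punctured}).

2. Choose $E\rightarrow T'$ so that $\Hom(T',T)\rightarrow\Hom(E,T)$ is onto. Then $R\Hom(E\sh{1},T)$ is the kernel of this map, which is reflexive. The isomorphism holds because $\Hom(F,T'[j])=0$ for $j\geq1$.

3. The $\Lambda$-module $\Hom(T,E\sh{1})$ is a cosyzygy of $\Hom(T,E)$. By Theorem~\ref{facts}, the cosyzygy functor permutes the finitely many indecomposable objects of $D_{sg}(\Lambda)$. So some power of it fixes them all.

4. Let $m$ be the top degree of $R\Hom(T,E)$. Choose $T'[-m]\rightarrow E$, with $T'\in\add T$, inducing a surjection in this degree, and replace $E$ by the cone. This lowers the top degree and does not change the image in $D_{sg}(\Lambda)$. After finitely many steps the cohomology lies in a single degree. After two more it is a second syzygy, hence reflexive. A shift of the resulting object lies in $\E$.
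\end{proof}

\subsection{Local duality}

The module $I=H^{1}(U,\OO_{U})=H^{2}_{\m}(R)$ is the injective hull of the residue field. For reflexive modules $N$ and $N'$, local duality says that the pairing $\tr(\beta b)$ gives an isomorphism
\begin{equation}\label{serre}
H^{1}(U,\sHom(N,N'))\simeq\Hom_{R}(\Hom_{R}(N',N),I).
\end{equation}
In particular, every proper submodule of $\Hom_{R}(N',N)$ is orthogonal to some class $\beta\neq0$.

Let $E,F\in\E$. Restricting a morphism $\phi:E\rightarrow F[1]$ to $U$ and using (\ref{punctured}), we get a class
$$[\phi]\in H^{1}(U,\sHom(M_{E},M_{F})).$$
For $g:E'\rightarrow E$ in $\E$ we have $[\phi g]=[\phi]M_{g}$. The next lemma tells us which classes arise in this way. It is in the spirit of Amiot's construction of Serre duality on quotient categories \cite{amiot} and of the relative Calabi-Yau structures of Brav-Dyckerhoff \cite{bd}.

\begin{lemma}\label{lagrangian}
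Let $E,F\in\E$ and $\gamma\in H^{1}(U,\sHom(M_{E},M_{F}))$. If $\tr(\gamma M_{f})=0$ for every $f:F\rightarrow E$, then $\gamma=[\phi]$ for some $\phi:E\rightarrow F[1]$.
\end{lemma}

\begin{proof}
Put $C=R\Hom(E,F)$ and consider the exact sequence
$$H^{1}(C)\rightarrow H^{1}(U,C)\rightarrow H^{2}_{\m}(C).$$
Local duality and (\ref{duality}) identify the last term with $\Hom_{R}(\Hom(F,E),I)$. Here $f\in\Hom(F,E)$ acts through the map $C\rightarrow R$ given by $\xi\mapsto\tr(\xi f)$. By naturality of the sequence with respect to these maps, the second arrow sends $\xi$ to the functional $f\mapsto\tr(\xi f)$. Now regard $\gamma$ as an element of $H^{1}(U,C)$ by means of (\ref{punctured}). It maps to zero by hypothesis, so it comes from $H^{1}(C)=\Hom(E,F[1])$.
\end{proof}

\section{McKay correspondence for crepant categories}\label{sectsurface}

This section is devoted to the following theorem.

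\begin{theorem}\label{surface}
Let $\D$ be a crepant category over a Kleinian singularity. Then there is a tautological object $T$ such that $R\Hom(T,E)$ is perfect over $\End(T)$ for every $E\in\D$. In particular, if $\D$ is indecomposable, then
$$\D\simeq\perf\End_{R}(M)\simeq\perf X_{M},$$
where $M=M_{T}$ and $X_{M}$ is a crepant partial resolution.
\end{theorem}

We keep the notation $T$, $M$, $\Lambda$, $\E$, and suppose that $R\Hom(T,-)$ takes some value that is not perfect. We shall show that $T$ can be enlarged.

\subsection{Covers}

By Lemma~\ref{basic} there is an object $F_{0}\in\E$ with $\Hom(T,F_{0})\neq0$ in $D_{sg}(\Lambda)$. Choose $c\geq0$ so that $\Hom(F_{0},F_{0}[j])=0$ for $j>c$, and set
$$\A=\{E\in\E\;|\;\Hom(F_{0},E[j])=0\mbox{ for }j>c\}.$$
This subcategory contains $F_{0}$ and $T$. It is closed under extensions, summands, and $E\mapsto E\sh{1}$. It will stand in for the aisle of a $t$-structure.

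\begin{defn}
A morphism $g:E'\rightarrow E$ in $\A$ is a {\it cover} if it fits into a triangle $F\rightarrow E'\rightarrow E\rightarrow F[1]$ with $F\in\A$.

Let $E\in\A$ and $x:M_{E}\rightarrow N$, where $N$ is an indecomposable reflexive module not in $\add M$. The pair $(E,x)$ is {\it essential} if $xM_{g}:M_{E'}\rightarrow N$ is a split surjection for every cover $g:E'\rightarrow E$.
\end{defn}

Covers are closed under composition, by the octahedral axiom. The identity is a cover, so in an essential pair $x$ is itself a split surjection.

\begin{lemma}\label{essential}
There exists an essential pair.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal{S}$ be the category of reflexive modules modulo morphisms that factor through $\add M$. Since $R\in\add M$, the endomorphism ring of $\bigoplus_{i}M_{i}$ in $\mathcal{S}$ has finite length. The radical of $\mathcal{S}$ is therefore nilpotent.

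Let $E\in\A$ and write $M_{E}=M'\oplus N_{1}\oplus\dots\oplus N_{r}$, with $M'\in\add M$ and the $N_{k}$ indecomposable and not in $\add M$. By assumption, the projection to $N_{1}$ ceases to be a split surjection after composing with some cover. A further cover does the same for $N_{2}$, and so on. We arrive at a cover $g$ of $E$ with $M_{g}$ in the radical of $\mathcal{S}$. Composing enough of these, we see that every $E\in\A$ has a cover $g$ such that $M_{g}$ factors through $\add M$.

Starting from $F_{0}$, choose such covers successively to get triangles
$$F_{j+1}\rightarrow E_{j}\rightarrow F_{j}\rightarrow F_{j+1}[1],\qquad F_{j+1}\in\A.$$
The exact functor $R\Hom(T,-):\D\rightarrow D_{sg}(\Lambda)$ kills the middle arrows, so it sends the right hand arrows to monomorphisms. It therefore sends the composition $F_{0}\rightarrow F_{c+1}[c+1]$ to a monomorphism. But this composition is zero because $F_{c+1}\in\A$. Thus $\Hom(T,F_{0})=0$ in $D_{sg}(\Lambda)$, a contradiction.
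\end{proof}

\begin{lemma}\label{terminal}
Let $(E,x)$ be essential and $F\in\A$. Then every map $M_{F}\rightarrow N$ has the form $xM_{f}$ for some $f:F\rightarrow E$.
\end{lemma}

\begin{proof}
The maps $xM_{f}$ form a submodule of $\Hom_{R}(M_{F},N)$. Let $\beta\in H^{1}(U,\sHom(N,M_{F}))$ be orthogonal to it. By (\ref{serre}) it is enough to show that $\beta=0$.

Lemma~\ref{lagrangian} gives $\phi:E\rightarrow F[1]$ with $[\phi]=\beta x$. Complete it to a triangle
$$F\rightarrow E'\stackrel{g}{\rightarrow}E\stackrel{\phi}{\rightarrow}F[1].$$
Then $g$ is a cover, and $\beta xM_{g}=[\phi g]=0$. Since $xM_{g}$ is a split surjection, $\beta=0$.
\end{proof}

\subsection{Minimal essential pairs}

For an essential pair, the endomorphisms $f$ of $E$ with $xM_{f}=0$ form a right ideal. Call the pair {\it minimal} if this ideal lies in the radical of $\End(E)$. In that case every endomorphism $f$ with $xM_{f}=x$ is invertible.

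Minimal essential pairs exist. Indeed $\End(E)$ is finite over the complete ring $R$, so a right ideal that is not in the radical contains a non-zero idempotent. If $(E,x)$ is not minimal we may thus write $E=E_{1}\oplus E_{2}$, with $E_{2}\neq0$ and $x$ vanishing on $M_{E_{2}}$. Adding $E_{2}$ to a cover of $E_{1}$ gives a cover of $E$, so $(E_{1},x)$ is again essential. By the Krull-Schmidt property this process stops.

\begin{propo}\label{universal}
Let $(E,x)$ be a minimal essential pair. Then $x$ is an isomorphism, and for every $F\in\A$ the map
$$\Hom(F,E)\rightarrow\Hom_{R}(M_{F},M_{E})$$
is bijective.
\end{propo}

\begin{proof}
\noindent Claim 1: If $F\in\A$ and $f:F\rightarrow E$ has $xM_{f}=0$, then $f$ factors through a morphism $b:T'\rightarrow E$ with $T'\in\add T$ and $xM_{b}=0$.

Take $a:F\rightarrow T'$ with cone $F\sh{1}$, and let $C$ be the cone of $(f,a):F\rightarrow E\oplus T'$. It is an extension of $F\sh{1}$ by $E$, so it lies in $\A$. The module $M_{C}$ is the cokernel of $M_{F}\rightarrow M_{E}\oplus M_{T'}$, so $(x,0)$ descends to a map $M_{C}\rightarrow N$. By Lemma~\ref{terminal} this comes from a morphism $C\rightarrow E$. Let $e:E\rightarrow E$ and $b':T'\rightarrow E$ be its components. Then
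$$ef+b'a=0,\qquad xM_{e}=x,\qquad xM_{b'}=0.$$
By minimality $e$ is invertible, and we take $b=-e^{-1}b'$.

\medskip
\noindent Claim 2: $x$ is an isomorphism.

The kernel $K$ of $x$ is a summand of $M_{E}$. By Lemma~\ref{basic} we can choose $F=E\sh{n}\in\A$ so that $\Hom(E,F[1])=\Hom(E,E[n+1])=0$ and so that $M_{F}$ agrees with $M_{E}$ up to summands in $\add M$. By Lemma~\ref{lagrangian} and (\ref{serre}), the first condition implies that every map $M_{F}\rightarrow M_{E}$ has the form $M_{f}$. Claim 1 then shows that every map $M_{F}\rightarrow K$ factors through $\add M$. By the second condition, $K\in\add M$.

Thus $K=M_{T''}$ with $T''\in\add T$. By the first part of Lemma~\ref{basic}, the inclusion of $K$ and a projection onto it make $T''$ a summand of $E$. Since $x$ vanishes on $K$, minimality gives $K=0$.

\medskip
The map in the statement is now surjective by Lemma~\ref{terminal}. It is injective by Claim 1, because $M_{b}=0$ implies $b=0$ by Lemma~\ref{basic}.
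\end{proof}

\begin{propo}\label{enlarge}
If $(E,x)$ is a minimal essential pair, then $T\oplus E$ is tautological.
\end{propo}

\begin{proof}
We have $E\in\E$, and $\End(T\oplus E)=\End_{R}(M\oplus M_{E})$ by Lemma~\ref{basic} and Proposition~\ref{universal}. It remains to see that $H^{j}=\Hom(E,E[j])$ vanishes for $j\neq0$.

For negative degrees, let $F\in\A$ and apply $\Hom(-,E)$ to $F\rightarrow T'\rightarrow F\sh{1}$. This identifies $\Hom(F,E[-1])$ with the kernel of
$$\Hom(F\sh{1},E)\rightarrow\Hom(T',E).$$
The kernel is zero by Proposition~\ref{universal}, since $M_{T'}\rightarrow M_{F\sh{1}}$ is onto. For $j\geq2$ the same triangle gives $\Hom(F,E[-j])\simeq\Hom(F\sh{1},E[1-j])$. By induction $\Hom(F,E[-j])=0$ for all $F\in\A$ and $j\geq1$, and in particular for $F=E$.

For degree one, complete $\phi\in H^{1}$ to a triangle
$$E\stackrel{i}{\rightarrow}E'\stackrel{g}{\rightarrow}E\stackrel{\phi}{\rightarrow}E[1].$$
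As $g$ is a cover and $x$ is an isomorphism, the sequence $0\rightarrow M_{E}\rightarrow M_{E'}\rightarrow M_{E}\rightarrow0$ splits. By Proposition~\ref{universal} a retraction of $M_{i}$ comes from a retraction of $i$. Hence $\phi=0$.

Finally, (\ref{duality}) gives a spectral sequence ${\rm Ext}_{R}^{p}(H^{q},R)\Rightarrow H^{p-q}$, in which $p\leq2$ and $q\geq0$. The only possible contribution in degree at least two is ${\rm Ext}^{2}_{R}(H^{0},R)$. This vanishes because $H^{0}=\End_{R}(M_{E})$ is reflexive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surface}]
Choose a tautological object $T$ such that $\add M_{T}$ contains as many of the $M_{i}$ as possible. If some $R\Hom(T,E)$ were not perfect, Lemma~\ref{essential} and Propositions~\ref{universal} and \ref{enlarge} would produce a tautological object with module $M_{T}\oplus N$, where $N\notin\add M_{T}$. This proves the first statement. The second follows from Lemma~\ref{split} and Theorem~\ref{facts}.
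\end{proof}

\section{McKay correspondence for compound Du Val singularities}\label{sectcdv}

Now let $R$ have dimension $d\geq2$. We call $R$ {\it compound Du Val} if there is a regular sequence $w_{1},\dots,w_{d-2}$, generating an ideal $J$, such that $R'=R/J$ is Kleinian. In dimension three, the isolated singularities of this kind are exactly the Gorenstein terminal ones \cite{reid}.

The restriction of a resolution to $R'$ need not be regular, even when the resolution is a variety. This is why we proved Theorem~\ref{surface} for all crepant categories.

\begin{theorem}\label{cdv}
Let $\D$ be a regular crepant category over a compound Du Val singularity $R$. Then there is an object $T$, having $\OO$ as a summand, such that
\begin{enumerate}
\item $\Hom(T,T[j])=0$ for $j\neq0$, and $\D=\sh{T}\times T^{\perp}$,
\item $M=\Hom(\OO,T)$ is reflexive, and $\End(T)=\End_{R}(M)$ is maximal Cohen-Macaulay of finite global dimension.
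\end{enumerate}
In particular, every strongly crepant categorical resolution of $R$ is $R$-linearly equivalent to the derived category of a non-commutative crepant resolution.
\end{theorem}

\begin{proof}
Write $\D=\perf A$ with $A$ semi-free over $R$, and put $A'=A/JA$. Since $R'$ is perfect over $R$, the conditions of Definition~\ref{crepant} are preserved, and $\perf A'$ is a crepant category over $R'$. Theorem~\ref{surface} gives a tautological object $T'=\OO'\oplus P'$, where $\OO'$ is the restriction of $\OO$. Put $\Lambda'=\End(T')$.

We lift $P'$ by the obstruction argument familiar from Rickard \cite{rick}. Represent it by a semi-free module, with underlying graded module $V\otimes_{\C}A'$. Suppose that its differential has been lifted to $V\otimes A/J^{n}A$. Extend it to a derivation $\partial$ of $V\otimes A/J^{n+1}A$. Then $\partial^{2}$ is a cocycle with class in
$$\Hom(P',P'[2])\otimes_{R'}J^{n}/J^{n+1}=0,$$
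so $\partial$ can be corrected to have square zero. The limit is a dg $A$-module $P$ whose terms are $J$-adic completions of free $R$-modules, and $P\otimes^{L}_{R}R'=P/JP=P'$. As $P$ is complete and $P'$ is finite, the derived Nakayama lemma shows that $P$ is finite. By regularity $P\in\D$.

Set $T=\OO\oplus P$. For $E\in\D$ we have
$$R\Hom(T,E)\otimes^{L}_{R}R'\simeq R\Hom(T',E\otimes^{L}_{R}R').$$
Taking $E=T$ and using Nakayama's lemma, we find that $R\Hom(T,T)$ is an algebra $\Lambda$ in degree zero, that the $w_{k}$ form a regular sequence on it, and that $\Lambda/J\Lambda=\Lambda'$. So $\Lambda$ and its summand $M$ are maximal Cohen-Macaulay. For general $E$ the right hand side is perfect over $\Lambda'$. Since $J\Lambda$ lies in the radical of $\Lambda$, the minimal projective resolution of $R\Hom(T,E)$ over $\Lambda$ is then bounded. Lemma~\ref{split} now gives 1.

The factor $\sh{T}=\perf\Lambda$ is again regular. So the simple $\Lambda$-modules are perfect, and $\Lambda$ has finite global dimension.

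It remains to identify $\Lambda$. Let $e\in\Lambda$ be the projector onto $\OO$, so that $e\Lambda e=R$ and $\Lambda e=M$. Since $T'$ is tautological, $\Lambda'/\Lambda'e\Lambda'$ has finite length. Hence the support of $\Lambda/\Lambda e\Lambda$ has dimension at most $d-2$. Away from this support $\Lambda\rightarrow\End_{R}(M)$ is an isomorphism by Morita theory. Both sides are reflexive, so it is an isomorphism everywhere.
\end{proof}

\begin{coro}\label{local}
Let $R$ be compound Du Val of dimension two or three. Any two strongly crepant categorical resolutions of $R$ are related by an $R$-linear equivalence that preserves $\OO$. Moreover:
\begin{enumerate}
\item In dimension two they are equivalent to the derived category of the minimal resolution, and to that of the completed preprojective algebra.
\item In dimension three they are equivalent to $D^{b}(X)$ for any projective crepant resolution $X$. If $R$ is terminal, they exist if and only if such an $X$ exists.
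\end{enumerate}
\end{coro}

\begin{proof}
By Theorem~\ref{cdv} the two resolutions are given by $\End_{R}(M)$ and $\End_{R}(M')$, with $R$ a summand of both modules. In dimension two $\add M=\add M'$ by Theorem~\ref{facts}. In dimension three $\Hom_{R}(M,M')$ is a tilting module with endomorphism ring $\End_{R}(M')$, by \cite{ir,iw}. In both cases the resulting equivalence takes $\Hom_{R}(M,R)$ to $\Hom_{R}(M',R)$.

Statement 1 and the first part of 2 follow, since the categories mentioned are strongly crepant categorical resolutions. The last assertion follows from Van den Bergh's theorem \cite{vdb2} that a Gorenstein terminal threefold singularity has a non-commutative crepant resolution if and only if it has a commutative one.
\end{proof}

\begin{example}
Dao \cite{dao} has shown that an isolated hypersurface singularity has no non-commutative crepant resolution if it is factorial of dimension three, or if it has even dimension at least four. By Theorem~\ref{cdv}, a compound Du Val singularity of either kind has no strongly crepant categorical resolution at all. This applies to $x^{2}+y^{3}+z^{5}+w^{7}=0$, and to every simple singularity of even dimension at least four.
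\end{example}

\section{Resolutions of surfaces and threefolds}\label{sectglobal}

Let $Y$ be a normal Gorenstein quasi-projective variety. A strongly crepant categorical resolution of $Y$ will mean an indecomposable admissible subcategory $\D\subset D^{b}(W)$, where $W$ is smooth and $\rho:W\rightarrow Y$ is proper, with the following properties. It is stable under tensoring with $\perf Y$, its Serre functor over $Y$ is the identity as a $Y$-linear dg functor, and it contains an object $\OO$ with $R\rho_{*}R\sHom(\OO,\OO)=\OO_{Y}$. The case where $\rho$ is birational and $\OO=\OO_{W}$ is the one considered in \cite{hs}.

\begin{theorem}\label{global}
Let $Y$ be a surface with Kleinian singularities or a threefold with Gorenstein terminal singularities. Then any two strongly crepant categorical resolutions of $Y$ are related by a $Y$-linear equivalence that preserves $\OO$. In particular, if $Y$ has a crepant resolution $X$, they are all equivalent to $D^{b}(X)$.
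\end{theorem}

\begin{proof}
Let $Y^{\circ}$ be the smooth locus. Let $\widehat{Y}$ be the disjoint union of the spectra of the complete local rings at the finitely many singular points, and let $\widehat{Y}^{\circ}$ be the preimage of $Y^{\circ}$ in it. Perfect complexes on $W$ satisfy formal gluing \cite{bhatt}, and the projection to $\D$ commutes with flat base change \cite{basechange}. So there is a fibre product of dg categories
$$\D\simeq\D|_{Y^{\circ}}\times_{\D|_{\widehat{Y}^{\circ}}}\D|_{\widehat{Y}}.$$

Over $Y^{\circ}$ every bounded coherent complex is perfect. The argument of Lemma~\ref{split} therefore shows that $\perf Y^{\circ}\otimes\OO$ is a direct factor of $\D|_{Y^{\circ}}$. Over each component of $\widehat{Y}$ we have a regular crepant category by Example~\ref{geometric}, and Theorem~\ref{cdv} gives a direct factor $\sh{T}=D^{b}(\End_{R}(M))$. The restriction of $\sh{T}$ to the punctured spectrum contains the category generated by $\OO$ as a direct factor. The two are equal, because $\End_{R}(M)$ has no non-trivial central idempotents over any open set.

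These factors thus glue to a direct factor of $\D$, which must be all of $\D$. Hence
$$\D\simeq\perf Y^{\circ}\times_{\perf\widehat{Y}^{\circ}}\prod D^{b}(\End_{R}(M)),$$
with the product taken over the singular points. Given a second resolution, Corollary~\ref{local} identifies the last factors. These identifications are $R$-linear and preserve $\OO$, so they restrict to the identity of $\perf\widehat{Y}^{\circ}$. They therefore induce an equivalence of the fibre products.
\end{proof}

\begin{rem}
Taking $Y=\C^{2}/G$, we find that every strongly crepant categorical resolution of the Kleinian singularity belongs to the chain of equivalences with which we began. In particular it contains a $\Gamma$-configuration of spherical objects, namely the simple $\Pi_{\Gamma}$-modules at the vertices, and carries the action of the affine braid group by their twists.
\end{rem}

\end{document}
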